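\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\eps}{\varepsilon}
\newcommand{\OR}{\mathrm{OR}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\bs}{\mathit{bs}}
\newcommand{\nxt}{\mathsf{next}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Strong Direct Product Theorems for Noisy Quantum Oracles\\ and Optimal Time-Space Tradeoffs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A strong direct product theorem shows that an algorithm with too few resources per instance solves $k$ independent instances only with probability $2^{-\Omega(k)}$. Such theorems are known for classical queries and for noiseless quantum queries. We prove one for every oracle given by a quantum channel and every relation, and we determine the exact number of queries per instance at which the exponential decay stops. In terms of the bounded-error query complexity $Q$ of one instance, this threshold is always $\Omega(Q^{1/3})$. The exponent $1/3$ is optimal, so the usual strong direct product statement is false for noisy oracles.

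For the $n$-bit $\OR$ with noise rate $p$ the threshold is $\Theta(\sqrt n+pn)$. This implies the tradeoff $T=\Omega(N^{3/2}/\sqrt S+pN^2/S)$ for sorting $N$ numbers, which is tight up to polylogarithmic factors for every $p$.
\end{abstract}

\section{Introduction}

\subsection{Direct product theorems}

This paper is about the following question:
\begin{quote}
If queries are noisy, how many are needed to solve $k$ independent instances of a problem with a success probability $\sigma$ that is not exponentially small?
\end{quote}
Klauck, \v Spalek, and de Wolf~\cite{ksw} answered it for the $\OR$ function at the two extremes. For a small constant $\alpha$, they showed that $\alpha kn$ classical queries, or $\alpha k\sqrt n$ noiseless quantum queries, give $\sigma=2^{-\Omega(k)}$. Their proofs of these two strong direct product theorems (SDPTs) are unrelated.

Both extremes are now well understood. Drucker~\cite{drucker} extended the classical theorem to all functions, and Ben-David and Blais~\cite{bb} sharpened it. The quantum theorem was extended to all polynomial-method bounds by Sherstov~\cite{sherstov} and to all functions by Lee and Roland~\cite{lr}. The strongest versions we know are the selective and list-decoding theorems of Beame, Kornerup, and Whitmeyer~\cite{bkw}, and the distributional theorem for relations of Ben-David and Ebtehaj~\cite{be}.

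Much less is known in between. Cojocaru et al.~\cite{cgls} proved a direct product theorem, not tight in general, for random-oracle games played with a mix of classical and quantum queries. Suruga~\cite{suruga} proved direct sum theorems for arbitrary channels, under the restriction that the instance to be queried is chosen classically.

We allow arbitrary channels and a superposition over instances. The relevant measure is the \emph{weight} of an algorithm: the sum, over all its queries, of the probability that the query register is not idle. For unitary oracles this is the Las Vegas complexity of Belovs and Yolcu~\cite{by}. Let $W_\eps(f)$ be the weight needed to solve $f$ with error $\eps$, and let $W(f)=\sup_{\eps>0}W_\eps(f)$. In Section~\ref{sec:sdpt} we prove:
\begin{quote}
{\bf SDPT for every oracle:}\\
Every $T$-query algorithm for $k$ instances of $f$ has $\sigma\le(1-\eps)^ke^{\eps T/W_\eps(f)}$. With $\rho k$ queries, the best success probability is $2^{-\Omega(k)}$ if $\rho<W(f)$, and $2^{-o(k)}$ if $\rho>W(f)$.
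\end{quote}
The inequality comes from charging an exponential discount for each query, as Ben-David and Blais~\cite{bb} do classically, and then applying parallel repetition for quantum interactive proofs. The converse is harder, because noise reveals to the environment the order in which the instances are served. We serve them in a superposition of all orders and then erase most of that order.

The \emph{$p$-noisy oracle} is the standard one, except that the queried index is measured with probability $p$. One search with it costs $\Theta(\sqrt n+pn)$ queries~\cite{hls,rosmanis}. Section~\ref{sec:or} gives:
\begin{quote}
{\bf SDPT for noisy $\OR$:}\\
For every $\gamma<1$ there is an $\alpha>0$ such that, for all $p$, computing $k$ instances of $\OR_n$ with $T\le\alpha k(\sqrt n+pn)$ noisy queries has $\sigma\le2^{-\gamma k}$.
\end{quote}
The two theorems of~\cite{ksw} are the cases $p=0$ and $p=1$.

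Next we compare the threshold with the bounded-error query complexity $Q(f)$. For classical and for noiseless quantum queries, $W(f)=\Omega(Q(f))$. Sections~\ref{sec:all} and~\ref{sec:tight} show what happens in general:
\begin{quote}
{\bf Optimal DPT in terms of query complexity:}\\
For every oracle and every $f$, using $T\le\alpha kQ(f)^{1/3}$ queries gives $\sigma=2^{-\Omega(k)}$. If the oracle flags its errors, the same holds with $Q(f)^{1/2}$. Both bounds are optimal up to logarithmic factors.
\end{quote}
In particular, there are oracles for which $k$ instances can be solved with vanishing error per instance at a cost of about $Q(f)^{1/3}$ queries each. So even the direct sum property fails, by a polynomial. The closest earlier phenomenon we know is in metrology, where Chiribella and Zhao~\cite{cz} overcome dephasing by spreading a probe over many paths.

\subsection{Time-Space tradeoffs}

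Sorting $N$ numbers in space $S$ takes $T=\Omega(N^2/S)$ classical queries~\cite{beame} and $T=\Omega(N^{3/2}/\sqrt S)$ noiseless quantum queries~\cite{ksw}. Section~\ref{sec:sort} determines the tradeoff for every noise rate, in the circuit model of~\cite{ksw}: up to polylogarithmic factors,
\[T=N^{3/2}/\sqrt S+pN^2/S.\]
Thus the full quantum speedup survives up to noise rate about $\sqrt{S/N}$, and more memory makes sorting more tolerant of noise. We do not improve the results of~\cite{ksw} on communication or on matrix products.

\section{Preliminaries}

\subsection{Oracles and weight}

All spaces are finite-dimensional. An \emph{oracle} consists of a finite set $X$ of inputs, a space $M$, and for each $x\in X$ operators $K_0(x),\dots,K_r(x)$ on $M$ with $\sum_jK_j^*K_j=\Id$. The query register has state space $\mathbb C\ket\bot\oplus M$. We call $\ket\bot$ \emph{idle} and $M$ \emph{active}, and write $\Pi$ for the projector onto $M$. A query applies the channel with Kraus operators
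\[\ket\bot\bra\bot+K_0(x),\quad K_1(x),\ \dots,\ K_r(x).\]
This is the standard way to put a channel under quantum control~\cite{ck}. We often purify a query by writing the index $j$ into a fresh \emph{environment} register. An outcome $j\ge1$ is a \emph{jump}.

The algorithm is not told whether a jump occurred. The \emph{flagged version} of an oracle does tell it: it acts on $M\otimes\mathbb C^2$ and flips the extra qubit at every jump. An oracle of this form is called \emph{flagged}.

For example, let $x\in\{0,1\}^n$ and $O_x\ket{j,b}=\ket{j,b\oplus x_j}$. The $p$-noisy oracle is
\[K_0=\sqrt{1-p}\,O_x,\qquad K_j=\sqrt p\,O_x(\ket j\bra j\otimes\Id)\quad(j\in[n]).\]
It is the usual quantum oracle for $p=0$, and it measures every queried index for $p=1$.

A \emph{problem} $f$ assigns to each $x$ a nonempty set of correct answers from a finite set. An algorithm alternates queries with input-independent operations, which we may take to be unitary, and then measures an answer. $Q(f)$ is the least number of queries that achieves error at most $1/3$ on every input. If $\psi_t$ is the purified state just before query $t$ on input $x$, then the \emph{weight} on $x$ is $\sum_t\norm{\Pi\psi_t}^2$. It is at least the expected number of jumps. $W_\eps(f)$ is the infimum of the worst-case weight over all algorithms with worst-case error at most $\eps$, regardless of their number of queries.

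\subsection{Many instances}

The problem $f^{(k)}$ asks for correct answers to all of $x^1,\dots,x^k$, and $\sigma$ denotes worst-case success probability. The oracle for $f^{(k)}$ acts on $\mathbb C^k\otimes M$. Its no-jump operator is $\sum_i\ket i\bra i\otimes K_0(x^i)$, and its jumps are $\ket i\bra i\otimes K_j(x^i)$ for $i\in[k]$ and $j\ge1$. Equivalently, each instance has its own query register, all $k$ registers are queried in parallel, and at most one of them is active. For the $p$-noisy oracle this is just the $p$-noisy oracle of the concatenated input.

So the instances have independent noise. Some such assumption is necessary. Suppose each query applied the phase $(-1)^{x^i+r}$ to $\ket i$, with one fresh random bit $r$ shared by all instances. Then a single instance could not be solved at all, while $k$ instances could be solved with probability $1/2$.

\section{Strong Direct Product Theorem for Arbitrary Oracles}\label{sec:sdpt}

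\subsection{The bound on the success probability}

We use perfect parallel repetition for quantum interactive proofs.

\begin{theorem}[Gutoski and Watrous~\cite{gw}; see also~\cite{gutoski}]\label{th:rep}
Suppose a referee exchanges quantum messages with one player for a fixed number of rounds, and then accepts or rejects. Let $v$ be the maximal acceptance probability. If $k$ independent copies of the referee run in parallel against one player, then the maximal probability that all of them accept is $v^k$.
\end{theorem}

\begin{theorem}[SDPT for every oracle]\label{th:main}
Let $0<\eps<1$ and $W_\eps(f)>0$. Every $T$-query algorithm for $f^{(k)}$ has
\[\sigma\le(1-\eps)^k\,e^{\eps T/W_\eps(f)}.\]
\end{theorem}

\begin{proof}
Fix $\lambda>\eps/W_\eps(f)$. Consider the following game with a referee who holds $x$. In each of $T$ rounds the player sends a query register. The referee measures it with the Kraus operators
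\[\ket\bot\bra\bot+e^{-\lambda/2}\Pi\qquad\text{and}\qquad\sqrt{1-e^{-\lambda}}\,\Pi,\]
where the second outcome is an \emph{alarm}. The referee then applies the oracle and returns the register. The player wins by giving a correct answer without having caused an alarm.

We claim that no player wins with probability at least $1-\eps$ on every $x$. Otherwise, turn such a player into an algorithm that performs the alarm measurement itself, and stays idle after an alarm. This algorithm has error at most $\eps$. If its $t$-th query has weight $w_t$, then the first alarm occurs in round $t$ with probability $(e^\lambda-1)w_t$. These probabilities sum to at most $\eps$. Hence the total weight is at most $\eps/\lambda<W_\eps(f)$, a contradiction.

The players' strategies form a compact convex set. By the minimax theorem there is therefore a distribution $\mu$ such that the game with $x\sim\mu$ has value at most $1-\eps$.

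Now play $k$ copies of this game using the algorithm for $f^{(k)}$. At most one of the $k$ registers is active. So in each round, the absence of alarms multiplies the all-idle component by $1$ and the rest of the state by $e^{-\lambda/2}$. Let the player damp the all-idle component by $e^{-\lambda/2}$ as well, using a measurement and giving up on its other outcome. Then each round multiplies the whole state by $e^{-\lambda/2}$, and all $k$ games are won with probability at least $e^{-\lambda T}\sigma$. Theorem~\ref{th:rep} gives $e^{-\lambda T}\sigma\le(1-\eps)^k$. Let $\lambda$ decrease to $\eps/W_\eps(f)$.
\end{proof}

\subsection{Serving many instances with few queries}

For the converse we run $k$ low-weight algorithms side by side. In each round only some of the $k$ query registers are active, and we want to pay only for those. Serving them in increasing order does not work: a jump would reveal how many earlier registers were active, which destroys the interference between idle and active states. The next lemma avoids this. Its decoder is a variant of the square-root measurement~\cite{hw}.

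\begin{lemma}\label{lem:mux}
Fix $\xi>0$. There is a procedure on $k$ query registers that makes $m$ queries to the oracle for $f^{(k)}$ and has the following property. Suppose at most $(1-\xi)m$ registers are active. Then for any two instances, the resulting state of their query registers, together with any workspace, is within trace distance $O_\xi(m^{-1/4})$ of the state obtained by querying both registers.
\end{lemma}

\begin{proof}
\emph{The decoder.} Consider the space spanned by the bijections from a set of $m$ \emph{items} to the \emph{slots} $[m]$. Permutations of the items act on this space. For a set $J$ of items and an injection $\tau:J\to[m]$, let $u_\tau$ be the uniform superposition of the bijections that extend $\tau$. The projector
\[P_J=\sum_{\mathrm{dom}\,\tau=J}\ket{u_\tau}\bra{u_\tau}\]
is the average of all permutations that fix $J$ pointwise.

The operator $G_j=\sum_{|J|=j}P_J$ commutes with all permutations, and hence with every $P_J$. Let $R_j$ project onto its range. Then $0=R_{-1}\le R_0\le\dots\le R_m=\Id$. For $|J|=j$ define
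\[M_J=(R_j-R_{j-1})\,G_j^{-1}P_J,\]
inverting $G_j$ on its range. These positive semidefinite operators sum to $\Id$, so $M_J\le P_J$. It follows that
\[\mathrm{Dec}=\sum_\tau\ket\tau\bra{u_\tau}M_{\mathrm{dom}\,\tau}^{1/2}\]
is an isometry. It commutes with renaming the items.

Apply Dec to $u_\tau$, where $\tau$ has domain $J$ and $\nu=m-|J|\ge\xi m$. Let $J'$ be the domain of the output, and put $d=|J'\setminus J|$ and $e=|J\setminus J'|$. Since $R_{|J|}u_\tau=u_\tau$, we always have $|J'|\le|J|$, that is, $e\ge d$. For a permutation $g$, the overlap $\bra{u_\tau}g\ket{u_\tau}$ is $1$ if $g$ fixes $J$ pointwise, and $0$ otherwise. So a given $J'$ has probability at most $\bra{u_\tau}P_{J'}\ket{u_\tau}=(\nu-d)!/(\nu-d+e)!$. A given value of $d$ thus has probability at most
\[
\sum_{e\ge d}\binom\nu d\binom{|J|}e\frac{(\nu-d)!}{(\nu-d+e)!}
\le\sum_{e\ge d}\frac{m^e}{d!\,e!\,\nu^{e-d}}
\le\exp(1/\xi)\,\frac{m^d}{(d!)^2}.
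\]
This is at most $\exp(1/\xi)4^{-d}$ for $d\ge6\sqrt m$, so $\mathrm E[d]=O_\xi(\sqrt m)$. By symmetry, each fixed item outside $J$ belongs to $J'$ with probability $q=\mathrm E[d]/\nu=O_\xi(m^{-1/2})$.

\emph{The procedure.} All steps are controlled on the set $I\subseteq[k]$ of active instances, which queries do not change. The items are the elements of $I$ together with dummies numbered $1,\dots,m-|I|$. Prepare the uniform superposition of bijections. In query $s$, send the register of the item in slot $s$, or $\bot$ if that item is a dummy. After $m$ queries, apply Dec and discard its output.

The environment records the set $J\subseteq I$ of instances that jumped, their jump indices $j_i$, and their slots $\tau:J\to[m]$. Put $j_i=0$ for $i\notin J$. On the sector $I$, the operator that belongs to this record is
\[
\sqrt{\frac{(m-|J|)!}{m!}}\ \bigotimes_{i\in I}K_{j_i}(x^i)\ \otimes\ g_{I,\tau},\qquad\text{where }g_{I,\tau}=\mathrm{Dec}\,u_\tau .
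\]
For $i\in I\setminus J$, the items of $I\setminus\{i\}$ arise from those of $I$ by renaming $i$ as the last dummy. So $g_{I,\tau}$ and $g_{I\setminus\{i\},\tau}$ agree on all outputs that do not mention this item, and their remaining parts are orthogonal. Their distance is therefore $\sqrt{2q}$.

Let $F$ be the set of the two given instances, and replace each $g_{I,\tau}$ by $g_{(I\setminus F)\cup J,\tau}$. Different sectors and different records are orthogonal, so this changes the purified procedure by $O_\xi(m^{-1/4})$ in operator norm. The modified procedure is an exact parallel query to all $k$ registers, followed by the creation of $\tau$ and $g$ from the environment and the query registers outside $F$. That last step does not affect the reduced state in the lemma.
\end{proof}

\subsection{The exact threshold}

\begin{theorem}\label{th:threshold}
Fix an oracle, a problem $f$, and $\rho>0$, and let $k\to\infty$.
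\begin{enumerate}
\item If $\rho<W(f)$, then every $\rho k$-query algorithm for $f^{(k)}$ has $\sigma=2^{-\Omega(k)}$.
\item If $\rho>W(f)$, then $\rho k$ queries suffice to answer each instance with error $o(1)$ on every input. They also suffice to achieve $\sigma=2^{-o(k)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
For the first part, choose $\eps$ with $\rho<W_\eps(f)$ and apply Theorem~\ref{th:main}.

For the second, fix $\eps>0$ and an algorithm $A$ with error $\eps$, weight at most $w<\rho$, and $R$ queries. Choose $\xi>0$ with $w+2R\xi<\rho$, and put $\Delta=\lceil\xi k\rceil$. Run $k$ copies of $A$ as follows. In each of the $R$ rounds, pick a random residue modulo $\Delta$. Measure the least integer $m\ge|I|+\Delta$ that has this residue, where $I$ is the active set. Then apply Lemma~\ref{lem:mux} with this $m$. Its hypothesis holds with $\xi/(1+2\xi)$ in place of $\xi$.

We show by induction on the round that the state of any two copies is within $o(1)$ of the product of their ideal states, uniformly in the inputs. Suppose this holds before round $t$, and let $w_t(x)$ be the weight of the $t$-th query of $A$ on $x$. Then $|I|$ has mean $\sum_iw_t(x^i)+o(k)$ and variance $o(k^2)$. By Chebyshev's inequality, it is within $o(k)$ of its mean with probability $1-o(1)$. Hence, for all but an $o(1)$ fraction of the residues, one value of $m$ has probability $1-o(1)$, and the measurement changes the state by $o(1)$. Since $m\ge\Delta\to\infty$, Lemma~\ref{lem:mux} completes the induction.

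With probability $1-o(1)$, the total number of queries is at most $(w+2R\xi+o(1))k<\rho k$. Stop if it would exceed $\rho k$. Each instance now has error at most $\eps+o(1)$, and letting $\eps$ tend to $0$ slowly makes this $o(1)$. By Markov's inequality, only $o(k)$ answers are wrong with probability $1-o(1)$. Guessing their positions and their correct values succeeds with probability $2^{-o(k)}$.
\end{proof}

\section{Strong Direct Product Theorem for Noisy OR}\label{sec:or}

It now suffices to bound the weight of one instance. The \emph{block sensitivity} $\bs(f)$ of a possibly partial function is the largest $b$ for which there are an input $x$ and disjoint sets $B_1,\dots,B_b$ such that flipping the bits of any one set changes $f(x)$. For the number of queries, bounds like the following are known~\cite{rosmanis,hls,ars}. We need one for the weight. As in Regev and Schiff~\cite{rs}, we follow the branch in which the relevant jumps do not occur.

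\begin{lemma}\label{lem:or}
Let $b=\bs(f)$ and $\eps<1/2$. For the $p$-noisy oracle, flagged or not,
\[W_\eps(f)\ge(1-2\eps)^2(\sqrt b+pb)/64.\]
\end{lemma}

\begin{proof}
Take an algorithm with error $\eps$ and weight at most $w$, and put $u=w/(\sqrt b+pb)$. We may assume $u\le1$. Let $\Pi_B$ project onto queries with index in $B$. On input $x$, some block $B$ among $B_1,\dots,B_b$ receives weight at most $w/b$. Let $y$ be $x$ with $B$ flipped.

Let $\chi_t$ and $\phi_t$ be the purified states before query $t$ on $x$ and $y$, restricted to records with no jump at an index in $B$. Put $\Delta_t=\phi_t-\chi_t$. Then
\[\sum_t\norm{\Pi_B\chi_t}^2\le w/b\qquad\text{and}\qquad\sum_t\norm{\Pi_B\phi_t}^2\le w.\]
Outside $B$ the two oracles agree, so
\[
\norm{\Delta_{t+1}}^2-\norm{\Delta_t}^2=(1-p)\norm{O_y\Pi_B\phi_t-O_x\Pi_B\chi_t}^2-\norm{\Pi_B\Delta_t}^2 .
\]
Dropping the factor $1-p$ and expanding both squares bounds this by $4\norm{\Pi_B\phi_t}\norm{\Pi_B\chi_t}$. For $p>0$ it is also at most
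\[
(1-p)\bigl(\norm{\Pi_B\Delta_t}+2\norm{\Pi_B\chi_t}\bigr)^2-\norm{\Pi_B\Delta_t}^2\le4\norm{\Pi_B\chi_t}^2/p .
\]
Summing over $t$, the final difference satisfies $\norm\Delta^2\le4w/\max(\sqrt b,pb)\le8u$.

On input $x$, a jump in $B$ has probability at most $pw/b\le2u$. So on input $y$ the algorithm outputs $f(x)$ with probability at least $1-\eps-2u-2\norm\Delta$. This must be at most $\eps$, which gives $1-2\eps\le2u+2\sqrt{8u}\le8\sqrt u$.
\end{proof}

\begin{theorem}[SDPT for noisy $\OR$]\label{th:or}
For every $0<\gamma<1$ there is an $\alpha>0$ such that the following holds for all $p\in[0,1]$ and all nonconstant $f$. Every algorithm for $f^{(k)}$ that makes
\[T\le\alpha k\bigl(\sqrt{\bs(f)}+p\cdot\bs(f)\bigr)\]
flagged $p$-noisy queries has $\sigma\le2^{-\gamma k}$, provided $\bs(f)\ge1$. For $\OR_n$ the bound is $T\le\alpha k(\sqrt n+pn)$, even if every instance has at most one~$1$.
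\end{theorem}

\begin{proof}
Choose $\eps<1/2$ with $1-\eps<2^{-\gamma}$. Apply Theorem~\ref{th:main} and Lemma~\ref{lem:or}, taking $\alpha$ small enough that $(1-\eps)\exp(64\alpha\eps/(1-2\eps)^2)\le2^{-\gamma}$.
\end{proof}

For $\OR_n$ this is tight up to the constant $\alpha$. One instance can be solved with $O(\sqrt n+pn)$ queries~\cite{rosmanis}, with one-sided error. Repeating until a 1 is found handles the nonzero instances, and a constant number of repetitions on every instance already gives $\sigma\ge2^{-\gamma k}$ for any fixed $\gamma>0$.

\section{A Bound for All Problems}\label{sec:all}

To state Theorem~\ref{th:main} in terms of $Q(f)$, we must convert an algorithm of small weight into one with few queries.

\subsection{Simulating flags}

The following is the error filtration technique of Gisin et al.~\cite{glmp}.

\begin{lemma}\label{lem:flag}
Suppose an algorithm for the flagged version of an oracle makes $R$ queries, has weight at most $w$, and causes at most $J$ jumps in expectation. For every $\ell$, it can be simulated with $\ell R$ unflagged queries, weight at most $w+RJ/\ell$, and additional error at most $J/\ell$.
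\end{lemma}

\begin{proof}
To simulate one query, attach to the active component a uniform superposition over $s\in[\ell]$. Make $\ell$ queries, sending the register only in query number $s$. Then test whether the $s$-register is still uniform, and flip the flag if it is not.

If there is no jump, the test passes and the effect is exactly $\ket\bot\bra\bot+K_0$. A jump in query $s$ has the effect $\ell^{-1/2}K_j\otimes\ket s$, which is flagged with probability $1-1/\ell$. So the simulation is exact, in its weight too, until a jump is missed. A miss happens with probability at most $J/\ell$, and the weight after it is at most $R$.
\end{proof}

\subsection{From weight to queries}

Between two jumps we use the catalyst construction of Belovs and Yolcu~\cite{by}. The new point is that the errors of successive stretches add in squared norm.

\begin{lemma}\label{lem:sim}
If $1\le Q(f)<\infty$, then $Q(f)=O(W_{1/10}(f)^3)$. For flagged oracles the exponent is $2$. It is $1$ if the oracle has no jumps or if $K_0=0$.
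\end{lemma}

\begin{proof}
Let $A$ have error $1/10$ and weight at most $w$. First, $w>1/100$. Indeed, query $t$ changes the inner product of the purified states on inputs $x$ and $y$ by at most $2\norm{\Pi\psi^x_t}\norm{\Pi\psi^y_t}$. So the final inner product is within $2w$ of $1$. If $w\le1/100$, then all output distributions are within $1/5$ of each other. Running $A$ on a fixed input would then solve $f$ without queries.

Let $A$ make $R$ queries, separated by unitaries $U_0,\dots,U_R$ on a space $H$ with active subspace $H_1$. Cut its run at the jumps into \emph{stretches}. Consider a stretch that starts after query $t_0$ in state $\psi$. Assuming no further jump, let $v_t$ be the active part of the state before query $t>t_0$, and let $\phi$ be the final state.

Put $v=\bigoplus_tv_t\in C=H_1^{\oplus R}$, with $v_t=0$ for $t\le t_0$. Define an input-independent unitary $U$ on $H\oplus C$ as follows. For $t=t_0+1,\dots,R$, apply $U_{t-1}$ to $H$ and then exchange $H_1$ with the $t$-th summand of $C$. Finally apply $U_R$. By construction,
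\begin{equation}\label{eq:cat}
U(\psi\oplus K_0v)=\phi\oplus v .
\end{equation}

We simulate the stretch by a \emph{stage} of $P$ flagged queries. Prepare $P^{-1/2}(\psi,\dots,\psi)\oplus0$ in $H^{\oplus P}\oplus C$. For $s=1,\dots,P$, apply $U$ to the $s$-th copy of $H$ and to $C$, and then make a query in which only the $C$-part is active. If a jump is flagged, measure the summand $t$ and start the next stage from time $t$. If there is no jump in $P$ queries, give up on the $C$-part. On the other part, discard $s$ and finish as $A$ does.

Suppose the stage had started with the additional vector $\eta=P^{-1/2}K_0v$ in $C$. By~\eqref{eq:cat}, every query would then act on exactly $P^{-1/2}v$. A jump $j$ at step $s$ would produce $P^{-1/2}K_jv$, and the finishing branch would produce $P^{-1/2}(\phi,\dots,\phi)$. These are exactly the outcomes of the stretch, together with an independent uniform $s$.

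Now keep all outcomes in a history register. Let $\Xi_i$ be the state of $A$ after $i$ stretches, with these uniform $s$-registers attached. Let $\Psi_i$ be the state of the simulation after $i$ stages, without the part that gave up. Branches that have finished are left unchanged. Stage $i$ is a linear contraction $Y_i$, and we have shown that
\[\Psi_i=Y_i\Psi_{i-1},\qquad\Xi_i=Y_i(\Xi_{i-1}+\eta_i),\]
where $\eta_i$ collects the vectors $\eta$ of all histories. The vector $\eta_i$ lies in the $C$-part, which is empty in both $\Xi_{i-1}$ and $\Psi_{i-1}$. Hence
\[\norm{\Xi_i-\Psi_i}^2\le\norm{\Xi_{i-1}-\Psi_{i-1}}^2+\norm{\eta_i}^2 .\]
The sum of $\norm v^2$ over all stretches and histories is the weight of $A$. Therefore $\norm{\Xi_i-\Psi_i}^2\le w/P$ for all $i$.

Run $J$ stages, with $J=P=\lceil100w\rceil$. By Markov's inequality, $A$ finishes correctly within $J$ stretches with probability at least $0.89$. So the simulation succeeds with probability at least $(\sqrt{0.89}-0.1)^2>0.71$. It makes $JP=O(w^2)$ flagged queries and causes at most $J$ jumps. Lemma~\ref{lem:flag} with $\ell=100J$ turns it into an unflagged algorithm with $O(w^3)$ queries and success probability above $0.7$.

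If there are no jumps, then $J=1$ suffices and no flags are needed. If $K_0=0$, then $\eta=0$, so $P=1$ suffices. In that case every active query jumps, so the algorithm can produce the flag itself.
\end{proof}

Theorem~\ref{th:main} with $\eps=1/10$ now gives:

\begin{theorem}[DPT for all problems]\label{th:all}
There is a constant $\alpha>0$ such that for every oracle and every problem with $1\le Q(f)<\infty$, every algorithm for $f^{(k)}$ with $T\le\alpha kQ(f)^{1/3}$ queries has $\sigma\le e^{-k/20}$. The exponent $1/3$ can be replaced by $1/2$ for flagged oracles, and by $1$ for oracles without jumps or with $K_0=0$.
\end{theorem}

The last case recovers the bounded-error SDPTs of Lee and Roland~\cite{lr} and of Drucker~\cite{drucker}, up to constants.

\section{Optimality of the Cube Root}\label{sec:tight}

We first describe a referee with private memory that can be beaten with small weight but not with few queries. We then turn this referee into an oracle.

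\subsection{A game}

Let $L$ be a multiple of $100$, $\delta=1/L$, and $J=2000L\lceil\ln L\rceil$. The referee's memory is either \emph{dead}, or consists of a \emph{level} $h\in\{0,\dots,J\}$ and a \emph{mode} $a$, $b$, or $c$. It starts at level $0$ in mode $c$. The active queries are $\ket a$, $\ket b$, and $\ket\nxt$, and an idle query does nothing.

Within a level we write states as $\ket{\text{mode},\text{query}}$, and put $\ket\pm=(\ket{a,a}\pm\ket{b,b})/\sqrt2$. The referee has the following Kraus operators:
\begin{enumerate}
\item The no-jump operator acts on each level as $\sqrt{1-\delta}\,\ket{b,b}\bra{b,b}$.
\item Each level has the two jumps $\sqrt{1-\delta}\,\ket{c,b}\bra{a,a}$ and $\sqrt\delta\,\ket{c,b}\bra+$.
\item Each level $h<J$ has a jump that takes $\ket{c,\nxt}$ to the state $(\ket{a,a}+\sqrt\delta\,\ket{b,b})/\sqrt{1+\delta}$ on level $h+1$. On level $J$, the corresponding jump is a \emph{win}: it writes a secret $z\in\{a,b\}$ in the query register and makes the memory dead.
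\item The remaining probability goes to jumps that make the memory dead. These occur with probability $\delta$ on $\ket-$, and with certainty on every basis state other than $\ket{a,a}$, $\ket{b,b}$, and $\ket{c,\nxt}$.
\end{enumerate}
The idea is that mode $a$ can be safely converted to $c$ only when it is queried with an equal amplitude of mode $b$. Since $b$ has weight only $\delta$, this takes about $L$ rounds. In each round $c$ must be separated from $b$, and without flags this takes about $L$ queries.

\begin{lemma}\label{lem:easy}
With flags, a player of weight at most $3J+1$ can win with probability arbitrarily close to $1$.
\end{lemma}

\begin{proof}
Send $\nxt$ to leave level $0$. At the start of each later level, move the returned query to the workspace. On its $a$-branch, prepare a counter with amplitude $\sqrt{\delta(1-\delta)^t}$ on each $t\in\{0,\dots,R-1\}$, and with the remaining amplitude on $R$. In step $t$, send the branch $(a,t)$ as the query $a$ and the $b$-branch as the query $b$, both with a blank workspace.

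The active part of the state is then $\sqrt{\delta(1-\delta)^t/(1+\delta)}\,(\ket{a,a}+\ket{b,b})$. It is orthogonal to $\ket-$, so every jump leads to mode $c$. After a jump, send $\nxt$. The level costs weight at most $2+1$, and fails with probability $(1-\delta)^R$. Take $R$ large.
\end{proof}

Let $P=L^2/100$ for the unflagged game, and $P=L/100$ for the flagged one.

\begin{lemma}\label{lem:level}
Suppose a player makes $P$ queries, none of them $\nxt$, from the start of a level $h\ge1$. If the memory dies with probability at most $\delta/100$, then it reaches mode $c$ with probability less than $1/2$.
\end{lemma}

\begin{proof}
Write the no-jump branch before query $t$ as $\ket a\alpha_t+\ket b\beta_t$, where the first register is the mode. Let $a_t$ be the workspace vector that accompanies the query $a$ in $\alpha_t$, and let $b_t$ be the one that accompanies the query $b$ in $\beta_t$. For $s<t$, let $\ket c\gamma_{s,t}$ be the branch whose only jump is $\sqrt{1-\delta}\,\ket{c,b}\bra{a,a}$ at query $s$.

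The active part of $\alpha_t$ leaves the no-jump branch, so $A:=\sum_t\norm{a_t}^2\le1$. Also $\norm{\beta_1}^2\le\delta$ and $\norm{\beta_{t+1}}^2\le\norm{\beta_t}^2-\delta\norm{\Pi\beta_t}^2$. Hence
\[\norm{\beta_t}^2\le\delta,\qquad\sum_t\norm{\Pi\beta_t}^2\le1 .\]
The bound on the probability of death gives
\[\sum_t\norm{a_t-b_t}^2\le\frac1{50},\qquad\sum_{s<t}\norm{\Pi\gamma_{s,t}}^2\le\frac\delta{100}.\]
Mode $c$ is reached with probability at most $(1-\delta)A+\frac\delta2\sum_t\norm{a_t+b_t}^2\le A+\delta$. By Cauchy--Schwarz, $A\le|\sum_t\ip{b_t}{a_t}|+\sqrt{1/50}$. It therefore suffices to show that $|\sum_t\ip{b_t}{a_t}|\le0.21$. In the flagged case this follows from $\sum_t\norm{b_t}^2\le P\delta=1/100$.

In the unflagged case, divide the queries into $L/100$ windows of length $L$. Let $\Gamma_t$ be the sum of $\gamma_{s,t}$ over all $s<t$ in the current window. Query $t$ has the effect
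\[
\beta_t\mapsto(\Id-\Pi)\beta_t+\sqrt{1-\delta}\,\ket b\,b_t,\qquad
\Gamma_t\mapsto(\Id-\Pi)\Gamma_t+\sqrt{1-\delta}\,\ket b\,a_t,
\]
where $\ket b$ is now the query register. Between queries, the same unitary acts on both vectors. So query $t$ increases $\norm\Gamma^2$ by at most $\norm{a_t}^2$, and it changes $\ip\beta\Gamma$ by
\[(1-\delta)\ip{b_t}{a_t}-\ip{\Pi\beta_t}{\Pi\Gamma_t}.\]
At the start of a window, $\Gamma=0$. At its end, $|\ip\beta\Gamma|\le\sqrt{\delta A'}$, where $A'$ is the window's share of $A$. These end values sum to at most $\sqrt{\delta L/100}=0.1$. Moreover,
\[\sum_t\norm{\Pi\Gamma_t}^2\le L\sum_{s<t}\norm{\Pi\gamma_{s,t}}^2\le\frac1{100},\]
so $\sum_t|\ip{\Pi\beta_t}{\Pi\Gamma_t}|\le0.1$. Together these give $(1-\delta)|\sum_t\ip{b_t}{a_t}|\le0.2$, and $\delta\le1/100$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:hard}
A player who makes at most $JP/4$ queries wins with probability at most $L^{-5}$.
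\end{lemma}

\begin{proof}
The query $\nxt$ always causes a jump, so we may assume the player measures whether it is about to send $\nxt$. Call a level \emph{long} if more than $P$ queries in it precede $\nxt$. Condition on the record up to the start of a level $h\ge1$. Let $u$ be the probability that the level is passed and is not long, and let $v$ be the probability that it is passed and is long. Put $y=\delta/100$.

Apply Lemma~\ref{lem:level} to the player who goes idle instead of sending $\nxt$. It gives $u<1/2$ or $u+v\le1-y$. In both cases $u+(1-2y)v\le1-y$. Multiplying over the levels,
\[\mathrm E\bigl[\mathbf 1_{\rm win}\,(1-2y)^{\#\text{long levels}}\bigr]\le(1-y)^J .\]
At most $J/4$ levels are long. So the winning probability is at most $(1-y)^J(1-2y)^{-J/4}\le e^{-yJ/4}\le L^{-5}$.
\end{proof}

\subsection{From the game to an oracle}

An oracle has no memory, so we hand the referee's memory to the algorithm, protected by the Clifford authentication code~\cite{abe}.

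Let $d$ be the dimension of the memory, $s$ a large integer, and $D$ a much larger power of $2$. An input is $x=(z,E_1,\dots,E_s)$, where each $E_i:\mathbb C^d\to\mathbb C^D$ consists of the first $d$ columns of a Clifford unitary (with a fixed choice of phase). The problem $f$ is to output $z$.

The space $M$ is the direct sum of a state $\ket{\mathsf{new}}$ and $s$ \emph{sectors}. Each sector is $\mathbb C^D$ tensored with the game's space of active queries. The query $\mathsf{new}$ causes a jump that picks a uniformly random $i$ and \emph{issues} the state $E_i\ket{0,c}\otimes\ket\nxt$ in sector $i$. On sector $i$, the oracle has a Kraus operator $E_iGE_i^*$ for each Kraus operator $G$ of the referee, and the additional jump $\Id-E_iE_i^*$. The no-jump operators of the sectors add up to $K_0$.

\begin{theorem}\label{th:tight}
There are oracles and functions $f$ with two possible values and arbitrarily large finite $Q=Q(f)$ such that $W(f)=O(Q^{1/3}\log^{2/3}Q)$. There are flagged ones with $W(f)=O(\sqrt{Q\log Q})$.
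\end{theorem}

By Theorem~\ref{th:threshold}, this many queries per instance give $\sigma=2^{-o(k)}$. So neither exponent in Theorem~\ref{th:all} can be increased.

\begin{proof}
We use the oracle above and its flagged version. One $\mathsf{new}$ query followed by the strategy of Lemma~\ref{lem:easy} finds $z$. With Lemma~\ref{lem:flag} and $\ell\to\infty$, we get $W(f)\le3J+2$ for both versions. We will show $Q(f)>JP/4$. This is $\Omega(J^3/\log^2J)$ without flags and $\Omega(J^2/\log J)$ with flags, which implies the theorem.

Let an algorithm make $T\le JP/4$ queries, and choose $x$ uniformly. Until a win occurs, its state does not depend on $z$. So it suffices to show that a win has probability less than $1/6$. Some sector is issued twice with probability at most $T^2/s$. Now fix $i$, $z$, and all encodings except $E=E_i$. We claim that a win in sector $i$, before that sector is issued a second time, has probability at most $(T/s)L^{-5}+o(1)$. Here $o(1)$ refers to $D\to\infty$ and is uniform over algorithms. Summing over $i$ then gives $TL^{-5}+T^2/s+o(1)$, which is below $1/6$ if first $s$ and then $D$ is large enough.

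To prove the claim, view the purified state as a function of $E$, with the mean-square norm. We use that the Clifford group is a unitary 2-design~\cite{dlt}. For memory basis states $h,h'$, every vector $v$, and every traceless matrix $B$, this gives
\begin{equation}\label{eq:design}
\mathrm E\,\norm{E^*v}^2=\frac dD\norm v^2,\qquad
\mathrm E\,|\bra hE^*BE\ket{h'}|^2\le\frac{\norm B_F^2}{D^2-1}.
\end{equation}
Before sector $i$ is issued, we may replace its jump $\Id-EE^*$ by $\Id$ and its other operators by $0$. The state then stays independent of $E$, so by the first identity the total error is $o(1)$. In this modified run no win occurs in sector $i$ before it is issued, and it is issued with probability at most $T/s$.

For the rest of the run, let $\iota$ be the isometry that maps $\ket u\ket h\in\mathbb C^D\otimes\mathbb C^d$ to the function $E\mapsto\sqrt D\,\bra uE\ket h$. Then $\Id\otimes\iota$ maps $\sum_{u,u'}B_{uu'}\ket u\ket{u'}\ket{h'}$ to $\sqrt D\,BE\ket{h'}$. In particular, the issued state is the image of $\ket\Phi\ket{0,c}$, where $\ket\Phi=D^{-1/2}\sum_u\ket u\ket u$.

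Applying $E\ket g\bra hE^*$ to $\sqrt D\,BE\ket{h'}$ gives $\sqrt D\,\bra hE^*BE\ket{h'}\,E\ket g$. Split $B$ into a multiple of $\Id$ and a traceless part, and use~\eqref{eq:design}. This shows
\[
\bigl\|E\ket g\bra hE^*\,(\Id\otimes\iota)-(\Id\otimes\iota)\bigl(\ket\Phi\bra\Phi\otimes\ket g\bra h\bigr)\bigr\|=O(\sqrt{d/D})
\]
in operator norm. The numbers of queries and of Kraus operators do not depend on $D$. So, up to a total error of $o(1)$, we may start sector $i$ from $\ket\Phi\ket{0,c}$ and let it act by the operators $\ket\Phi\bra\Phi\otimes G$ and $\Id-\ket\Phi\bra\Phi$.

A player in the game can implement this experiment with $T$ queries. The player holds both halves of $\Phi$ and simulates everything outside sector $i$. In sector $i$, it treats the orthogonal complement of $\Phi$ as a jump, and otherwise forwards the query to the referee. By Lemma~\ref{lem:hard}, conditioned on the record up to the issue, this player wins with probability at most $L^{-5}$. This proves the claim.
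\end{proof}

\section{Time-Space Tradeoff for Noisy Quantum Sorting}\label{sec:sort}

The input consists of $N$ numbers of $O(\log N)$ bits each. A query XORs the $j$-th number into a register, and measures $j$ with probability $p$. As in~\cite{ksw}, a circuit works on $S$ qubits and writes the numbers in descending order at predetermined gates. We follow the slicing argument of that paper, with $\OR$ instances in place of its threshold problem.

\begin{theorem}
Let $S\le N/8$. Every bounded-error sorting circuit with $T$ flagged $p$-noisy queries and space $S$ satisfies
\[T=\Omega\bigl(N^{3/2}/\sqrt S+pN^2/S\bigr).\]
If $S$ is at least a sufficiently large multiple of $\log N$, then this number of queries is achievable up to polylogarithmic factors, even without flags.
\end{theorem}

\begin{proof}
Put $k=2S+2$ and $n=\lfloor N/(2k)\rfloor$. Among the first $N/2$ outputs, form $n$ groups of $k$ consecutive ones. These occupy disjoint slices of the circuit. Consider the slice that produces the outputs $i,\dots,i+k-1$.

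Given $x^1,\dots,x^k\in\{0,1\}^n$, each with at most one $1$, form a list from $i-1$ copies of $N$, the $kn$ numbers $r\cdot x^r_j$, and zeros. The slice's correct outputs include $r$ exactly when $\OR_n(x^r)=1$. One flagged noisy query to $x^1,\dots,x^k$ simulates a query to the list. Indeed, XORing a fixed nonzero string is a one-bit XOR after a linear change of basis. At the constant positions we query $\bot$ and apply the noisy operation locally.

Every $S$-qubit density matrix is at most $2^S$ times the maximally mixed one~\cite{aaronson}. So the slice, started in the maximally mixed state, computes $\OR_n^{(k)}$ with probability at least $\frac23\cdot2^{-S}>2^{-k/2}$. By Theorem~\ref{th:or} with $\gamma=1/2$, it contains $\Omega(k(\sqrt n+pn))=\Omega(\sqrt{SN}+pN)$ queries. There are $\Omega(N/S)$ slices, which gives the lower bound.

For the upper bound we adapt Klauck's algorithm~\cite{klauck}. Suppose that between $r/2$ and $r$ positions are marked, and let $t=\lceil\min(\sqrt{N/r},1/(4p))\rceil$. Run Grover's algorithm for a uniformly random number of iterations below $t$, using two queries per iteration. No jump occurs with probability at least $1/2$, so a marked position is found with probability $\Omega(t^2r/N)$~\cite{bbht}. A candidate can be checked by a classical query, which the noise does not affect. Hence $O((\sqrt{N/r}+pN/r)\log N)$ queries find a marked position with error $1/\mathrm{poly}(N)$. If $r$ is unknown, try $r=N,N/2,\dots$ in turn.

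Make the numbers distinct by appending their positions, and let $m=\Theta(S/\log N)$. By unmarking each number once it is found, we can list $m+1$ numbers from a given interval, or all of them if there are fewer. This takes $O((\sqrt{mN}+pN\log N)\log N)$ queries and space $S$. Binary search on the lower end of the interval finds the next $m$ outputs with $O(\log N)$ such listings. Repeat this $\lceil N/m\rceil$ times, padding each repetition to a fixed length.
\end{proof}

\section{Open Problems}

The oracle of Section~\ref{sec:tight} is artificial. For the $p$-noisy standard oracle, we do not know whether $W(f)=\Omega(Q(f))$ holds for every function; Theorem~\ref{th:or} gives this for $\OR$. Second, a logarithmic gap remains between Theorems~\ref{th:all} and~\ref{th:tight}. Finally, Theorem~\ref{th:threshold} takes $k\to\infty$, and it would be interesting to know how many instances are needed before the savings appear.

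\end{document}
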